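# Whether a random 3-manifold is Haken depends on the generating set

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every genus $g\ge2$ and a natural family of finite symmetric generating sets of the mapping class group, we prove that a random Heegaard splitting is non-Haken with probability tending to one. The same holds for an open dense set of step distributions. In genus two we give other finite symmetric generating sets for which a random Heegaard splitting is Haken with probability tending to one. We also obtain infinitely many non-Haken hyperbolic 3-manifolds with injectivity radius bounded below.

## 1. Introduction

A closed orientable irreducible 3-manifold is *Haken* if it contains an orientable incompressible surface of positive genus. Agol [Ag] constructed non-Haken manifolds of large Heegaard genus. He then asked how the density of non-Haken manifolds behaves as a natural complexity tends to infinity.

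We study this question in the model of Dunfield and Thurston [DT]. Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and fix handlebodies $H,H'$ with boundary $\Sigma$. For $w\in\mathrm{Mod}(\Sigma)$, form $M(w)$ by gluing $p\in\partial H'$ to $w(p)\in\partial H$. Let $E(w)$ be the mapping torus of $w$. A random 3-manifold is $M(w_n)$, where $w_n=g_1\cdots g_n$ is a random walk. Dunfield and Thurston point out that limiting probabilities could depend on the generators, although those they compute do not.

**Previous results.** With probability tending to one, $M(w_n)$ has first Betti number zero [DT]. It is also hyperbolic, with Hempel distance growing linearly (Maher [Ma]). By Hartshorn [Har], it therefore has no incompressible surface of genus less than a constant times $n$. These results leave separating surfaces of large genus undecided.

Infinite families of non-Haken hyperbolic manifolds have been constructed by long Dehn fillings, starting with Thurston and Hatcher–Thurston [HT]. They include Agol's examples and Li's examples of large Hempel distance [Li]. Worden [Wo] found small knots of large Heegaard genus. Kalfagianni [Ka] found, in each genus, a surface bundle whose only incompressible surface is the fibre. To my knowledge, the limiting probability of being Haken was not known for any generating set.

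**New results.** A *curve* is an isotopy class of essential simple closed curves, and $T_c$ is the Dehn twist about $c$. For a finite set $\mathcal C$ of curves, put
$$\mathcal S(\mathcal C,K)=\{T_c^k: c\in\mathcal C,\ 1\le|k|\le K\}.$$
Let $\mathcal S'(\mathcal C,K)$ be the subset in which nonseparating curves are allowed only the exponents $\pm1$.

**Theorem A.** *For each $g\ge2$ there is a finite set $\mathcal C_0$ of curves, whose twists generate $\mathrm{Mod}(\Sigma)$, with the following property. Let $\mathcal C\supset\mathcal C_0$ be finite, let $K$ be sufficiently large, and let $w_n$ be the simple random walk on $\mathcal S(\mathcal C,K)$. Then, with probability tending to one exponentially fast:*

1. *Every action of $\pi_1M(w_n)$ on an $\mathbb R$-tree has a fixed point. In particular $M(w_n)$ is irreducible and non-Haken.*
2. *Every closed connected orientable incompressible surface in $E(w_n)$ is isotopic to the fibre.*

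**Theorem B.** *For $g=2$, the set $\mathcal C_0$ can be chosen so that the following also holds. Let $\mathcal C\supset\mathcal C_0$ be finite, let $K$ be sufficiently large, and let $w_n$ be the simple random walk on $\mathcal S'(\mathcal C,K)$. Then $M(w_n)$ is Haken with probability tending to one.*

So in genus two the limiting probability of being Haken is $0$ for one finite symmetric generating set and $1$ for another.

The non-Haken behaviour is the generic one. Let $\|f\|$ be the least number of powers of twists about curves of $\mathcal C$ whose product is $f$. Let $\mathcal P$ be the space of probability measures $\mu$ on $\mathrm{Mod}(\Sigma)$ with $\sum\mu(f)\|f\|<\infty$, with the metric $\sum|\mu(f)-\mu'(f)|(1+\|f\|)$.

**Theorem C.** *For every $g\ge2$ and an open dense set of step distributions in $\mathcal P$, conclusions 1 and 2 of Theorem A hold with probability tending to one.*

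Long Dehn fillings produce short geodesics. Our exponents stay bounded, which gives the following.

**Corollary D.** *For some $\epsilon>0$ there are infinitely many closed non-Haken hyperbolic 3-manifolds with injectivity radius at least $\epsilon$ at every point.*

Sections 2–4 prove A, C and D. Sections 5 and 6 prove B and can be read independently. I do not decide the case of the Humphries generators, or whether Theorem B holds for $g\ge3$.

## 2. A flux identity for actions on trees

Trees are $\mathbb R$-trees and actions are isometric. An element or subgroup is *elliptic* if it fixes a point. An action is *trivial* if the whole group is elliptic. Write $\ell(a)=\min_x d(x,ax)$. We use these standard facts [Se, CM].

- **(T1)** Finitely many pairwise intersecting subtrees have a common point.
- **(T2)** An elliptic element $a$ fixes the midpoint of $[x,ax]$.
- **(T3)** For every $x$, $\ell(a)=\max\{0,d(x,a^2x)-d(x,ax)\}$. If $d(x,ax)=\ell(a)$, then $d(x,a^kx)=|k|\ell(a)$.
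- **(T4)** For any four points, two of the sums $d_{01}+d_{23}$, $d_{02}+d_{13}$, $d_{03}+d_{12}$ are equal.

**Lemma 2.1.**

1. *If $a,b,ab$ are elliptic, so is $\langle a,b\rangle$.*
2. *If $a,b,[a,b]$ are elliptic, so is $\langle a,b\rangle$.*
3. *If $\langle a,b\rangle$, $\langle b,c\rangle$ and $abc$ are elliptic, so is $\langle a,c\rangle$.*

*Proof.* (1) This is Serre's lemma. If $abx=x$, both $a$ and $b$ fix the midpoint of $[x,bx]=[x,a^{-1}x]$.

(2) By (1), some point $x$ is fixed by $a$ and $ba^{-1}b^{-1}$. Then $a$ fixes $[x,b^{-1}x]$, and $b$ fixes its midpoint.

(3) Suppose $\mathrm{Fix}(a)$ and $\mathrm{Fix}(c)$ are disjoint. Each of $\mathrm{Fix}(b)$ and $\mathrm{Fix}(ab)$ meets both of them, using (1) for the pair $ab,c$. So $b$ and $ab$ fix the bridge between them. Then so does $a$, a contradiction. ∎

Triangulations are $\Delta$-complex structures. Let $Z$ be a closed oriented triangulated surface, and let $u,u'$ be real functions on its edges. Set
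$$\omega_Z(u,u')=\sum_{\text{triangles}}\det\begin{pmatrix}1&1&1\\u(e_1)&u(e_2)&u(e_3)\\u'(e_1)&u'(e_2)&u'(e_3)\end{pmatrix},$$
where $e_1,e_2,e_3$ are the sides of the triangle in cyclic order.

Let $j:Z\to X$ be a map to a connected CW complex, and let $\pi_1X$ act on a tree. Pull the universal cover of $X$ back to $Z$. A *placement* is an equivariant map from the vertices of this cover to the tree. It assigns a length $u(e)$ to each edge of $Z$.

A *colouring* always means a partition into finitely many classes. The next lemma is a version for trees of Hatcher's isotropy theorem [Hat].

**Lemma 2.2.** *If $j_*[Z]=0$, the pairs (action, placement) can be coloured so that $\omega_Z(u,u')=0$ for any two pairs of the same colour.*

*Proof.* Using the mapping cylinder, assume $j$ is an inclusion. Fix a singular 3-chain bounded by the fundamental cycle of $Z$. Extend each placement equivariantly to the other vertices of this chain.

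For each tetrahedron, let $s_1,s_2,s_3$ be the three sums in (T4). The colour records a pair of indices for which these sums are equal. Direct expansion shows that the determinants of the four oriented faces add up to
$$\det\begin{pmatrix}1&1&1\\s_1&s_2&s_3\\s_1'&s_2'&s_3'\end{pmatrix}.$$
When the colours agree, this matrix has two equal columns. Now sum over the chain. ∎

Put $\pi=\pi_1\Sigma$ and fix a one-vertex triangulation of $\Sigma$. Its edges $\gamma_e$ generate $\pi$. For an action $\rho$ of $\pi$, let
$$D(\rho)=\inf_x\max_e d(x,\gamma_ex).$$
By Lemma 2.1(1) and (T1), $D(\rho)=0$ exactly when $\rho$ is trivial.

For each action, up to equivariant isometry, choose a placement whose length vector $v(\rho)$ has entries at most $2D(\rho)$. Define the *flux* $\Phi(\rho,\rho')=\omega_\Sigma(v(\rho),v(\rho'))$. Then
$$|\Phi(\rho,\rho')|\le C_1D(\rho)D(\rho').\tag{1}$$

For a mapping class $f$, write $\rho f=\rho\circ f_*$, so that $\ell_{\rho f}(c)=\ell_\rho(f(c))$. For a multicurve $A$, write $T_A=\prod_{c\in A}T_c$ and $\ell_\rho(A)=\sum_{c\in A}\ell_\rho(c)$.

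**Proposition 2.3.**

**(a)** *For each multicurve $A$, the pairs $(\rho,k)$ with $k\in\mathbb Z$ can be coloured so that pairs of the same colour satisfy*
$$\Phi(\rho T_A^k,\rho'T_A^{k'})-\Phi(\rho,\rho')=2(k-k')\sum_{c\in A}\ell_\rho(c)\ell_{\rho'}(c).\tag{2}$$

**(b)** *For each handlebody with boundary $\Sigma$, the actions factoring through its fundamental group can be coloured so that $\Phi$ vanishes on pairs of the same colour.*

**(c)** *The same holds for the actions in which all curves of a given pants decomposition are elliptic.*

*Proof.* (a) Give the annulus about each $c\in A$ oriented coordinates in $(\mathbb R/\mathbb Z)\times[0,1]$, with $T_c(\theta,s)=(\theta+s,s)$. Let $X$ consist of two copies $\Sigma_0,\Sigma_1$ of $\Sigma$, identified outside these annuli. The two copies of the annulus about $c$ form a torus $Z_c$, and
$$[\Sigma_1]-[\Sigma_0]-\sum_c[Z_c]=0.$$

Define $r_k:X\to\Sigma$ to be the identity on $\Sigma_0$ and $T_A^k$ on $\Sigma_1$. Pull $\rho$ back by $r_k$. On $\Sigma_0$ and $\Sigma_1$ use the placements giving $v(\rho)$ and $v(\rho T_A^k)$.

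The torus $Z_c$ has an oriented basis $\lambda,\mu$ which $r_k$ sends to $c,c^k$. Triangulate it by two triangles, each with sides $\lambda,\mu,\lambda+\mu$ in this cyclic order. Place its vertex at a point minimally displaced by $c$. By (T3), the edge lengths are $\ell_\rho(c)\cdot(1,|k|,|k+1|)$.

If $k,k'$ are both nonnegative or both negative, each of the two triangles contributes $(k-k')\ell_\rho(c)\ell_{\rho'}(c)$. Apply Lemma 2.2 to the disjoint union of these surfaces, and add the sign of $k$ to the colour. The space $X$ does not depend on $k$, so there are finitely many colours.

(b) This is Lemma 2.2 with $X$ the handlebody.

(c) Take a second triangulation of $\Sigma$ in which the pants are subcomplexes, separated by annuli of two triangles each. The pants groups are elliptic by Lemma 2.1(1). So we can place all vertices of each lifted pair of pants at a single point.

Every triangle then has a specified side of length zero, and its other two sides have equal length. Hence all its determinants vanish. Apply Lemma 2.2 with $X=\Sigma$ and $Z$ the two triangulated copies of $\Sigma$, oppositely oriented. ∎

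## 3. Rigid pairs of pants decompositions

We first prove a group-theoretic counterpart, in every genus, of Agol's path of pants decompositions of a planar surface.

**Lemma 3.1.** *Every compact connected oriented surface $Y$ with $\chi(Y)<0$ has a sequence of curves $c_1,\dots,c_m$ with the following property. Choose any integers $k_i$, and put $f_j=T_{c_1}^{k_1}\cdots T_{c_j}^{k_j}$. If the boundary curves and all the curves $f_j(c_j)$ are elliptic in an action of $\pi_1Y$, then the action is trivial.*

*Proof.* We induct on the number of curves in a pants decomposition. For a pair of pants, the empty sequence works by Lemma 2.1(1).

Otherwise, we claim there are curves $a,a'$, and components $Y_a,Y_{a'}$ of the surfaces obtained by cutting along them, with this property: an action is trivial whenever $\pi_1Y_a$, $\pi_1Y_{a'}$ and the boundary curves of $Y$ are elliptic.

- If $Y$ has positive genus, take $a,a'$ meeting once. Let $G$ be the group of the complement of the one-holed torus they span, so $[a,a']\in G$. The cut surfaces have groups $\langle G,a\rangle$ and $\langle G,a'\rangle$. By Lemma 2.1(2), $\langle a,a'\rangle$ is elliptic too. Apply (T1).
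- If $Y$ is planar, write $\pi_1Y=\langle x_1,\dots,x_r\rangle$, with boundary curves $x_i$ and $x_1\cdots x_r$. Take the subsurfaces with groups $\langle x_1,\dots,x_{r-1}\rangle$ and $\langle x_2,\dots,x_r\rangle$. Lemma 2.1(3), applied to $x_1,\ x_2\cdots x_{r-1},\ x_r$, makes $\langle x_1,x_r\rangle$ elliptic. Apply (T1).

Now list $a$, then the sequence for $Y_a$, then $a'$, then the sequence for $Y_{a'}$. Let $\rho$ satisfy the hypothesis, and let $f$ be the product of the twists preceding $a'$.

By induction, $\pi_1Y_a$ is elliptic for $\rho$. Since $f$ preserves $Y_a$, it is also elliptic for $\rho f$. By induction applied to the rest of the list, $\pi_1Y_{a'}$ is elliptic for $\rho f$. So $\rho f$ is trivial, and hence so is $\rho$. ∎

**Proposition 3.2.** *There are pants decompositions $P,Q$ of $\Sigma$ and a constant $C_2$ such that every action of $\pi$ satisfies*
$$D(\rho)\le C_2\bigl(\ell_\rho(P)+\ell_\rho(Q)\bigr).\tag{3}$$

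*Proof.* Fix $P$, and use Lemma 3.1 for $\Sigma$ with all exponents equal to $k$. Suppose that for every $k>0$ there is a nontrivial action $\rho$ in which the curves of $P$ and $f_m(P)$ are elliptic. Record:

- the colours of $\rho$ and $\rho f_m$ from Proposition 2.3(c);
- the colours of the pairs $(\rho f_{j-1},k)$ from Proposition 2.3(a);
- an index $j$ with $\ell_\rho(f_j(c_j))>0$, which exists by Lemma 3.1.

Two values $k\ne k'$ have the same record. Sum (2) over the $m$ twists. The left side is zero, and the right side is $k-k'$ times a positive number. This is a contradiction.

So for some $Q=f_m(P)$, ellipticity of the curves of $P\cup Q$ forces triviality. If (3) failed, rescaling would give actions with $D=1$ and $\ell(P)+\ell(Q)\to0$. Take their ultralimit, based at points moved at most $2$ by the generators. It is an action on an $\mathbb R$-tree with $D\ge1$. By (T3), all curves of $P\cup Q$ are elliptic in it, a contradiction. ∎

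Fix these $P$ and $Q$. They have no common curve, since the tree dual to such a curve would violate (3). Hence they fill $\Sigma$.

**Lemma 3.3.** *For each multicurve $A$ and $\delta>0$ there is $K_1$ with the following property. If $\tau=\prod_{c\in A}T_c^{k_c}$, with all $k_c\ge K_1$ or all $k_c\le-K_1$, then every action satisfies*
$$\ell_\rho(A)\le\delta\bigl(D(\rho)+D(\rho\tau)\bigr).$$

*Proof.* Suppose there are counterexamples $(\rho_i,\tau_i)$ with $\min_c k_{c,i}\to+\infty$; the negative case is identical. Put $W_i=D(\rho_i)+D(\rho_i\tau_i)$. Pass to a subsequence in which the colours for the successive twists are constant, and one fixed $c_0\in A$ has $\ell_{\rho_i}(c_0)>\delta W_i/|A|$. These actions are nontrivial, so $W_i>0$.

For large $i$, (1) and (2) give
$$2\min_c(k_{c,i}-k_{c,1})\,\frac{\delta^2}{|A|^2}W_iW_1\le C_1W_iW_1.$$
This is impossible as $i\to\infty$. ∎

Call a product $\tau$ as in Lemma 3.3 *steep*.

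**Lemma 3.4.** *For a sufficiently large threshold $K_1$, the following holds. Let $\tau_P,\tau_Q$ be steep products of twists about $P,Q$, and let $\sigma=\sigma_-\tau_P$ and $\sigma_+=\sigma\tau_Q$ be nontrivial actions. Let $\lambda$ be the largest of the numbers*
$$\ell_{\sigma_-}(c)\ \ (c\in Q),\qquad \ell_{\sigma_+}(c)\ \ (c\in P).$$
*Then $0<D(\sigma)\le\lambda/\sqrt{2C_1}$.*

*Proof.* Put $s=\ell_\sigma(P)+\ell_\sigma(Q)$ and $p=3g-3$. Twisting about a multicurve preserves the lengths of its curves. So (3) gives $D(\sigma)\le C_2s$ and $D(\sigma_\pm)\le C_2(s+p\lambda)$. Lemma 3.3 then gives $s\le\delta C_2(4s+2p\lambda)$. Take $\delta$ small. ∎

Fix this $K_1$.

## 4. Non-Haken manifolds

Call $w$ *flexible* if there is a nontrivial action $\rho$ of $\pi$ such that either

- $\rho$ factors through $\pi_1H$ and $\rho w$ factors through $\pi_1H'$, or
- $\rho w$ is equivariantly isometric to $\rho$.

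**Lemma 4.1.** *If $w$ is not flexible, conclusions 1 and 2 of Theorem A hold for $w$.*

*Proof.* The group $\pi$ surjects onto $\pi_1M(w)$, so every action of the latter is trivial. Thus $\pi_1M(w)$ has no nontrivial splitting. This excludes incompressible surfaces and, by the Poincaré conjecture, essential spheres.

Let $F\subset E(w)$ be a closed connected orientable incompressible surface. The action on its dual tree is minimal. The normal subgroup $\pi$ is elliptic, so it fixes the whole tree. Hence $\pi\subset\pi_1F$. Both are closed surface groups, so the index is finite. As $\pi_1F/\pi$ embeds in $\mathbb Z$, the groups are equal. Then $F$ is isotopic to the fibre by Waldhausen [Wa]. ∎

Fix a finite set $\mathcal A$ of multicurves. Consider words $w=s_1\cdots s_N$ with letters $s_i=T_{A_i}^{k_i}$, where $A_i\in\mathcal A$.

A *$P$-block* is a subword whose multicurves partition $P$, and similarly for $Q$. A *gate* is a subword consisting of a $Q$-block, a steep $P$-block, a steep $Q$-block and a $P$-block, in that order. The letters of its first and last blocks are *outer*.

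**Proposition 4.2.** *Take a word with $N$ letters and $r$ disjoint gates. Choose the exponents of the outer letters independently, each uniformly from a set of $K$ integers, and keep everything else fixed. Then*
$$\Pr(w\text{ is flexible})\le C_0\,C^NK^{-r/2}.$$
*Here $C$ depends only on $\mathcal A,P,Q$, and $C_0$ only on $H,H'$.*

*Proof.* For each exponent vector giving a flexible word, choose a witness $\rho$ and put $\rho_i=\rho s_1\cdots s_i$.

At each gate, apply Lemma 3.4 with $\sigma$ the action at the middle of the gate. Choose a curve attaining $\lambda$, and call the corresponding outer letter *heavy*. Lengths of the curves of a block are constant through that block. So the chosen curve has length $\lambda>0$ at the heavy letter.

The *type* of the exponent vector records:

- which kind of flexibility holds, and in the first case the colours of $\rho_0,\rho_N$ from Proposition 2.3(b);
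- the colour of each pair $(\rho_{i-1},k_i)$;
- the heavy letter and chosen curve of each gate.

There are at most $C_0C^N$ types. Fix one. At least $r/2$ gates have their heavy letter on the same side, say in the last block; the other case is symmetric. Let $J$ be the set of these heavy letters. It suffices to show that two vectors $k,k'$ of this type which agree off $J$ are equal. The type then has probability at most $K^{-|J|}$.

Put $\Phi_i=\Phi(\rho_i,\rho_i')$. By (2), $\Phi_i=\Phi_{i-1}$ unless $i\in J$ and $k_i\ne k_i'$. For such an $i$, the number $\Phi_{i-1}$ equals the flux at the middle of the gate. By (1) and Lemma 3.4, and then by (2),
$$|\Phi_{i-1}|\le\tfrac12\lambda\lambda',\qquad|\Phi_i-\Phi_{i-1}|\ge2\lambda\lambda'.$$
So $|\Phi_i|>|\Phi_{i-1}|$. Thus $k\ne k'$ would imply $|\Phi_N|>|\Phi_0|$.

But $\Phi_0=\Phi_N=0$ for the first kind of flexibility, and $\Phi_0=\Phi_N$ for the second. ∎

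**Proof of Theorems A and C.** Let $\mathcal C_0$ be any finite set containing $P\cup Q$ whose twists generate. Let $\nu_K$ be uniform on
$$\{T_c^k:c\in P\cup Q,\ K<k\le2K\}.$$

*Claim.* Given $\alpha,L>0$, there is $K_0(\alpha,L)$ with the following property. Suppose $\mu\ge\alpha\nu_K$ for some $K\ge K_0$, and $\sum\mu(f)\|f\|\le L$. Then $\Pr(w_n\text{ is flexible})\to0$, exponentially fast if $\mu$ has finite support.

To prove this, take $K\ge K_1$. Sample each step from $\nu_K$ with probability $\alpha$, and from the remainder of $\mu$ otherwise. Spell each step $g_i$ with $\|g_i\|$ letters, taking $\mathcal A=\mathcal C$.

Divide the steps into consecutive groups of $4p$, where $p=3g-3$. With probability at least $(\alpha/2p)^{4p}$, a group is sampled entirely from $\nu_K$ and forms a gate. So for some $q>0$ independent of $K$, with probability tending to one there are at least $qn$ such gates and at most $(L+1)n$ letters. The convergence is exponential when the support is finite.

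Condition on everything except the outer exponents of these gates. Proposition 4.2 bounds the conditional probability of flexibility by $C_0C^{(L+1)n}K^{-qn/2}$. For large $K$ this decays exponentially, which proves the claim.

The uniform measure on $\mathcal S(\mathcal C,K)$ dominates $|\mathcal C|^{-1}\nu_{\lfloor K/2\rfloor}$ and has $L=1$. With Lemma 4.1, this proves Theorem A.

For Theorem C, consider the measures for which, for some $\alpha,L$ and $K\ge K_0(\alpha,L)$, we have $\mu>\alpha\nu_K$ on the support of $\nu_K$ and $\sum\mu(f)\|f\|<L$. They form an open set. For any $\mu\in\mathcal P$ and $0<\varepsilon<1$, this set contains $(1-\varepsilon)\mu+\varepsilon\nu_K$ for large $K$. That measure is within $O(\varepsilon)$ of $\mu$, uniformly in $K$. So the set is dense. ∎

**Proof of Corollary D.** Fix a complete marking $\mathfrak m$ of $\Sigma$. Let $d$ be distance in the curve complex, and let $\mathcal D(H)$ be the set of meridians of $H$.

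We use the main theorem of [BMNS] in the following form. Suppose all proper subsurface projection distances between $\mathfrak m$ and $w\mathfrak m$ are at most $R$, and
$$d(\mathfrak m,w\mathfrak m)\le R+\min\{d(\mathcal D(H),w\mathfrak m),\ d(\mathcal D(H'),w^{-1}\mathfrak m)\}.\tag{4}$$
If $d(\mathfrak m,w\mathfrak m)$ is large, then $M(w)$ is hyperbolic and uniformly bilipschitz to a model manifold. The models have injectivity radius bounded below, and their diameters tend to infinity with $d(\mathfrak m,w\mathfrak m)$.

Take $\mathcal A=\{P,Q\}$ and $K\ge K_1$ with $C^4K^{-1/2}<1$. Let $G$ be the semigroup generated by the elements $T_Q^{-k}T_P^l$ with $K<k,l\le2K$.

By Thurston's construction [Th], these generators preserve a Teichmüller disc and act on it by matrices with all entries at least $1$. Norms of products therefore grow exponentially, so words in them trace uniform quasigeodesics in the disc. The corresponding Teichmüller geodesics stay near an orbit, and hence in a fixed thick part. By Rafi [R1, R2], the proper subsurface projections are uniformly bounded for $w\in G$, and the words trace uniform quasigeodesics in the curve complex.

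Fix a generator $\varphi$. Masur domains are nonempty and open, and $\mathrm{Mod}(\Sigma)$ acts minimally on projective laminations. So we can choose $H$ and $H'$ whose Masur domains contain the attracting and repelling laminations of $\varphi$, respectively. Their meridians do not accumulate at these points of the boundary of the curve complex [BMNS, §2].

For a fixed large $t$ and all $w\in\varphi^tG\varphi^t$, the Gromov products of $w\mathfrak m$ with $\mathcal D(H)$, and of $w^{-1}\mathfrak m$ with $\mathcal D(H')$, are then uniformly bounded. This gives (4).

A product $w'$ of $2r$ generators consists of $r$ gates. By Proposition 4.2, for every large $r$ some $\varphi^tw'\varphi^t$ is not flexible. These give the required manifolds. ∎

## 5. Incompressible surfaces in genus two

From now on $g=2$. As in [Ag], we build surfaces by joining pairs of pants with annuli.

A *state* is a weighted multicurve $y=ma+nb$, where $a,b$ are distinct disjoint unoriented nonseparating curves and $m,n\ge0$ are coprime integers. Write $y(e)$ for the weight of a curve $e$. Cutting $\Sigma$ along the curves of positive weight gives a surface $B(y)$. It is a four-holed sphere or a twice-holed torus, so $\pi_1B(y)$ is free of rank three.

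For curves $f,f'$ in a four-holed sphere, let $\Delta(f,f')$ be half their intersection number. It is even exactly when they partition the boundary components in the same way.

A *theta system* is a pants decomposition by three nonseparating curves. Each of its two pants is adjacent once to each curve. A *step* from $y$ to $y'$ is a theta system $\Theta$ containing both supports, of one of two kinds:

- *ordinary*: $|y(e)-y'(e)|$ has the same positive value $t$ for all three $e\in\Theta$;
- *exceptional*: $y$ and $y'$ are distinct single curves. Here put $t=1$.

Let $y$ be an interior state of a path, between steps $\Theta,\Theta'$. A curve is a *peak* if its weight is smaller in both neighbouring states. The path is *admissible* if one of the following holds at each interior state.

- **(A1)** The state has two curves, and the third curves $f,f'$ of $\Theta,\Theta'$ satisfy $\Delta(f,f')\ge2$.
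- **(A2)** Both steps are ordinary, $\Theta\ne\Theta'$, and there is at most one peak.
- **(A3)** Both steps are ordinary and there is no peak.
- **(A4)** The state is a curve $a$. One step is exceptional, joining $a$ to $b$ in $\{a,b,d\}$. The other is ordinary, with system $\{a,d,d_0\}$, and $\Delta(b,d_0)\ge2$ in $B(a+d)$.

Say that some conjugacy classes *bind* a noncyclic free group if there is no nontrivial free product decomposition in which each is conjugate into a factor.

**Lemma 5.1.** *Curves $f,f'$ in a four-holed sphere $B$ with $\Delta(f,f')\ge2$ bind $\pi_1B$. Also, $f'$ binds the rank-two free group $\pi_1B/\langle\langle f\rangle\rangle$.*

*Proof.* The quotient $\Gamma=\pi_1B/\langle\langle f,f'\rangle\rangle$ is the group of a two-bridge link of determinant $\Delta(f,f')$. This link is nontrivial and non-split, so $\Gamma$ is neither free nor a nontrivial free product.

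Suppose $\pi_1B=G_1*G_2$ nontrivially. If both curves are conjugate into one factor, then $\Gamma$ has a nontrivial free group as a free factor. This is impossible. The same argument proves the second assertion.

If $f\in G_1$ and $f'\in G_2$ up to conjugacy, then $G_1/\langle\langle f\rangle\rangle$ is free, being a free factor of the free group $\pi_1B/\langle\langle f\rangle\rangle$. Similarly $G_2/\langle\langle f'\rangle\rangle$ is free. So $\Gamma$ is free, a contradiction. ∎

**Proposition 5.2.** *Let $M=H\cup_\Sigma H'$ have Hempel distance at least three. Suppose an admissible path joins a meridian of $H$ to a meridian of $H'$, and no endpoint of an exceptional step is a meridian of either handlebody. Then $M$ is Haken.*

*Proof.* **Trimming.** End the path at its first state consisting of meridians of $H'$. Start it at the last earlier state consisting of meridians of $H$. Call the result $y_0,\dots,y_r$. The distance assumption gives $r\ge3$.

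The state $y_0$ is a single curve. Otherwise its discs would cut $H$ into a ball, and $y_1$ would also consist of meridians. Likewise $y_r$ is a single curve. The first and last steps are ordinary.

**The surface.** Write $M=H\cup(\Sigma\times[0,r])\cup H'$. We construct a surface $F$ meeting level $i$ in $2y_i(e)$ parallel copies of each curve $e$.

In the slab of a step $\Theta$, take $t$ horizontal copies of each of the two pants. The annulus about $e\in\Theta$, times the height interval, is $e\times(\text{square})$. The pants give $t$ marked points on each vertical side of the square. In this region, $F$ is $e$ times the following disjoint arcs.

- If the weight of $e$ drops, join the $t$ leftmost bottom points to the left side and the $t$ rightmost to the right side. Join the remaining bottom points to the top.
- If the weight rises, use the same picture upside down.
- For the third curve of an exceptional step, use one horizontal arc.

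Cap off with two parallel discs in each handlebody.

**The complement.** Let $V$ be $M$ cut along $F$. Cut $V$ further along the annuli between adjacent parallel curves in levels $1,\dots,r-1$. The pieces are as follows.

1. Products $Y\times I$, with $Y$ a pair of pants or an annulus. The cutting annuli are $\partial Y\times I$.
2. For $0<i<r$, a copy $W_i$ of $B(y_i)\times I$, lying between the highest pants below level $i$ and the lowest pants above it. Each curve $e$ with larger weight in a neighbouring state contributes annuli on that side. It contributes one annulus with core $e$ if $y_i(e)=0$. Otherwise it contributes two, whose cores are the boundary curves $e_\pm$ of $B(y_i)$.
3. Two solid tori $W_0,W_r$, obtained by cutting the handlebodies along the discs.

There is one modification. The annulus of $W_1$ with core $y_0$ lies in level $0$ and is not cut. Instead, the ball between the two discs is attached there as a 2-handle. The same happens at $W_{r-1}$, which is distinct from $W_1$.

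We claim that every piece satisfies:

$(*)$ *The cores of the cutting annuli are homotopically nontrivial, and every essential disc meets them at least twice.*

This is clear for the products. In $W_0$, the cores are the two curves of $y_1$. They are parallel on the boundary torus and, by the trimming, are not meridians. So $(*)$ holds for $W_0$, and likewise for $W_r$.

The other pieces are handlebodies of genus at least two. There it is enough to exclude essential discs disjoint from the cores. Indeed, if a disc met the cores just once, the frontier of a neighbourhood of the disc and that core would be such a disc.

First consider $W_i$ without a 2-handle. Its cores are clearly nontrivial.

*Case (A1).* The cores include $f,f'$, which bind by Lemma 5.1.

*Case (A4).* The cores include $b,d_0$, which bind $G=\pi_1B(a+d)$. A disjoint essential disc would give a nontrivial action of $\pi_1B(a)$ on a simplicial tree with trivial edge stabilizers, in which $G$ fixes a vertex. Now $\pi_1B(a)$ is generated by $G$ and an element conjugating one nontrivial element of $G$ to another. A nontrivial element fixes at most one vertex, so this extra generator fixes the same vertex. This is a contradiction.

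*Cases (A2) and (A3).* The rest of $\partial W_i$ consists of annuli and four pants. A bottom and a top pair of pants are joined along $e_+$ or $e_-$ exactly when $e$ is a peak. So each component is an annulus, a pair of pants, or, in case (A2), a union $Y\cup Y_1$ of two pants along one curve. It suffices to show that these are $\pi_1$-injective, which is clear for the first two kinds.

The group of $Y\cup Y_1$ is free of rank three. The surface $B(y_i)$ deformation retracts to $Y$ with an arc attached. So $\pi_1Y$ is a free factor of $\pi_1B(y_i)$, and hence of the image of $\pi_1(Y\cup Y_1)$. It is a proper factor, because $\Theta\ne\Theta'$ and so a boundary curve of $Y_1$ crosses $\Theta$. The image therefore has rank three. Free groups of finite rank are Hopfian, so the map is injective.

Now consider $W_1$ with its 2-handle; $W_{r-1}$ is symmetric. Write $y_0=a$ and $y_1=b+d$, and let $f$ be the third curve of the next step. The curves $b_\pm,d_\pm$ remain nontrivial in homology. If $\Delta(a,f)\ge2$, then $f$ binds by Lemma 5.1.

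Otherwise, note that the next step removes $b$ or $d$, so there is a peak. We are therefore in case (A2), with exactly one peak and $\Delta(a,f)=1$. The 2-handle turns the bottom pants into annuli. Each component of the boundary outside the cutting annuli is then a top pair of pants with a collar. Since $a$ and $f$ partition $\partial B(y_1)$ differently, these pants map isomorphically onto the first homology of the piece. So $f$ is nontrivial and the pants are $\pi_1$-injective. This proves $(*)$.

**Incompressibility.** Take a compressing disc for $\partial V$ in $V$ meeting the cutting annuli minimally. The usual surgeries remove circles of intersection and arcs inessential in the annuli. If arcs remain, an outermost one cuts off a disc meeting the cores once, contradicting $(*)$.

So the disc lies in one piece. By $(*)$, its boundary bounds a disc in the boundary of that piece. This disc contains no core, so it lies in $\partial V$, a contradiction.

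Thus the boundary of a regular neighbourhood of $F$ is incompressible in $M$. It has a component of positive genus, since the cores are nontrivial in the graph of groups for $V$. Finally, $M$ is irreducible by Haken's lemma. ∎

## 6. Proof of Theorem B

A state does not remember orientations, so $ma+nb$ represents both $m[a]+n[b]$ and $m[a]-n[b]$. We follow a homology class through the random word, and use this ambiguity to steer it. Homology classes are primitive and taken up to sign.

### Two kinds of admissible path

For a class $x$, let $\mathcal B_x$ be the following graph. Its vertices are the states that can be oriented to represent $x$. Whenever $x=m[a]+n[b]$ with $m,n>0$, and $\{a,b,d\}$ is a theta system with $[d]=[a]+[b]$, an edge joins
$$ma+nb\quad\text{to}\quad(m-t)a+(n-t)b+td,\qquad t=\min(m,n).$$
This is the genus-two complex of minimizing cycles. It is a tree, by Bestvina–Bux–Margalit [BBM]. Its edges are ordinary steps.

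**Lemma 6.1.** *Geodesics in $\mathcal B_x$ are admissible.*

*Proof.* Consider two distinct edges at $y$. Suppose $\Theta=\Theta'$. The real cycles on $\Theta$ representing $x$ form a line, and the two edges are intervals on opposite sides of $y$. Each weight of $y$ increases on one side, so (A3) holds.

Suppose $\Theta\ne\Theta'$. Then (A2) holds unless $y=ma+nb$ has two peaks. In that case both third curves are homologous to $[a]+[b]$, so they partition $\partial B(y)$ in the same way. Hence $\Delta$ is even and nonzero, and (A1) holds. ∎

For the second kind, take a theta system $\{a,b,d\}$. Choose nonseparating curves $d_0\subset B(a+d)$ and $d_1\subset B(b+d)$ with $\Delta(b,d_0)\ge2$ and $\Delta(a,d_1)\ge2$. The *special path*
$$d+d_0,\quad a,\quad b,\quad d+d_1$$
is admissible by (A4). It joins a vertex of $\mathcal B_{[a]}$ to a vertex of $\mathcal B_{[b]}$. Its first and last steps are ordinary.

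### Steering

A separating curve $c$ splits $H_1(\Sigma)$ into the homology groups of two one-holed tori. So $\mathcal B_x$ has a unique vertex $y(x,c)$ disjoint from $c$. Let $R_c\in\mathrm{Sp}(4,\mathbb Z)$ act by $+1$ on one summand and $-1$ on the other. Then
$$y(R_cx,c)=y(x,c)=T_c\,y(x,c).\tag{5}$$

A *route* along a sequence $c_1,\dots,c_m$ of separating curves consists of:

- classes $x_i^-$ and $x_i^+\in\{x_i^-,R_{c_i}x_i^-\}$ for each $i$;
- for each $i<m$, a *segment* from $y(x_i^+,c_i)$ to $y(x_{i+1}^-,c_{i+1})$. It is either a special path, or the geodesic in $\mathcal B_{x_i^+}$ with $x_{i+1}^-=x_i^+$.

The route goes from $x_1^-$ to $x_m^+$. It is *constant* if all its classes agree.

Fix a class $z$ and a word length $|\cdot|$ on $\mathrm{Sp}(4,\mathbb Z)$. Put $h(x)=\min\{|A|:Az=\pm x\}$. Then $h(Ax)\le h(x)+|A|$, and $h$ vanishes only at $z$.

**Lemma 6.2.** *There is a palindromic sequence $c_1,\dots,c_m$ of separating curves, two consecutive members of which fill $\Sigma$, with the following property. Every $x\ne z$ has a route along it to a class $x'$ with $h(x')<h(x)$. These routes can be chosen to use only finitely many special paths in total.*

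*Proof.* The elements $R_c$ generate a noncentral normal subgroup $\Lambda$ of $\mathrm{Sp}(4,\mathbb Z)$. It has finite index by Margulis's normal subgroup theorem. Choose $l$ so that every coset has a representative of length at most $l$.

If $h(x)>l$, write $x=A_1A_2z$ with $|A_1|=l+1$ and $|A_2|=h(x)-l-1$. Some $\lambda\in\Lambda$ has $|\lambda A_1|\le l$, and then $h(\lambda x)<h(x)$. Only finitely many $\lambda$ are needed. Write each as a product of elements $R_c$, and list those curves in the order of application.

Only finitely many $x$ have $0<h(x)\le l$. For each, join a curve of class $x$ to a curve of class $z$ by a chain of nonseparating curves, consecutive ones being distinct and disjoint. Choose a special path for each consecutive pair. List a separating curve disjoint from its first state, followed by one disjoint from its last state.

Concatenate all these lists and a filling pair, and append the reverse of the result. For a given $x$, use the appropriate sublist and keep the class constant elsewhere. ∎

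Fix these routes, and give $z$ the constant route. Enlarge $\mathcal C_0$ to contain $c_1,\dots,c_m$.

### Units in a random word

Let $w_n=g_1\cdots g_n$ be the walk on $\mathcal S'(\mathcal C,K)$. Let $L,L'\subset H_1(\Sigma)$ be the kernels of the maps to $H_1(H),H_1(H')$.

Call a position $j$ *forbidden* if $w_j[a]\in L\cup w_nL'$ for one of the finitely many endpoints $a$ of exceptional steps in our routes. Separating twists act trivially on homology, so the walk is lazy modulo each prime $p$ and equidistributes in $\mathrm{Sp}(4,\mathbb F_p)$. Letting $p\to\infty$ shows that $\Pr(w_j[a]\in L)\to0$ as $j\to\infty$. The same argument applies from the other end of the word. So the expected number of forbidden positions is $o(n)$.

Divide the letters into consecutive groups of $m$. A group is a *unit* if its curves are $c_1,\dots,c_m$ in order and it has no forbidden position. Let $u$ be the number of units. For some $q>0$ independent of $K$, with probability tending to one,
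$$u\ge qn,\qquad\#\{\text{nonseparating letters}\}\le2|\mathcal C|n/K.\tag{6}$$

Assume (6), and condition on everything except the exponents in units. These exponents do not affect homology, so they are independent and uniform on $2K$ values.

For a set $U$ of units, construct a path $\Pi(U)$ as follows. Call the letters in units of $U$ *sites*. Start at a fixed nonseparating meridian $a_0$ of $H$, carrying the class $\xi=[a_0]$. Take the units of $U$ from left to right. For a unit starting at position $j$:

1. Append the geodesic in $\mathcal B_\xi$ from the current state to $y(\xi,w_jc_1)$. This also counts as a segment.
2. Take the chosen route from $x=w_j^{-1}\xi$ to $x'$. For each $i<m$, append its $i$th segment translated by $w_{j+i-1}$.
3. Replace $\xi$ by $w_jx'$.

The segments fit together by (5). Since sites act trivially on homology, the construction has the following property.

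$(\dagger)$ *For a site $j$, the following segment translated by $w_j^{-1}$, and the preceding segment translated by $w_{j-1}^{-1}$, do not depend on the exponents in units of $U$.*

A *junction* is a maximal string of sites joined by segments of length zero, lying between two segments of positive length. Each unit has a segment of positive length, between its filling pair. So a junction meets at most two units.

Let $\Theta,\Theta'$ be the steps entering and leaving a junction. Both are ordinary. The junction is *good* if $\Theta\ne\Theta'$ and, when its state has two curves, (A1) holds. Otherwise it is *bad*. If all junctions are good, then $\Pi(U)$ is admissible.

**Lemma 6.3.** *With all other exponents fixed, a junction is bad for at most two values of the exponent $k$ at its first site.*

*Proof.* Let this site be $g_j=T_c^k$, and translate by $w_{j-1}^{-1}$. By $(\dagger)$, the two systems are $\Theta$ and $T_c^k\Theta''$, where $\Theta,\Theta''$ do not depend on $k$.

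The system $\Theta''$ crosses the separating curve $c$, so its images under the powers of $T_c$ are distinct. This settles the case of a one-curve state.

For a two-curve state, let $f,f''$ be the third curves. Then $\Delta(f,T_c^kf'')=|\alpha+2k\beta|$ for integers $\alpha,\beta$ with $|\beta|=\Delta(f,c)\Delta(f'',c)\ne0$. This is at most $1$ for at most two values of $k$. ∎

### Removing bad junctions

Start with $U$ the set of all units. While $\Pi(U)$ has a bad junction, remove from $U$ the one or two units meeting the leftmost bad junction, and rebuild the path. The next estimate is in the spirit of Moser–Tardos [MT] and of Gouëzel's pivoting argument [Go].

**Lemma 6.4.** *For large $K$, fewer than $u/10$ units are removed, with probability tending to one.*

*Proof.* In round $i$, let $j_i$ be the first site of the leftmost bad junction. Let $p_i$ be the number of remaining units to the left of its unit. The removal does not change the path through the first $p_i$ units. Junctions starting in the first $p_i-1$ units therefore stay good, so $p_{i+1}\ge p_i-1$.

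Record $p_i$, the position of $j_i$ in its unit, and the number of units removed. For $s\le u$ rounds, the sequence $p_i+i$ is nondecreasing with values in $[1,2u]$. So there are at most $8^u(2m)^s$ records.

A record determines the successive sets $U$ and the sites $j_i$. Fix one. Reveal the exponents of the removed units round by round, revealing the exponent at $j_i$ last in round $i$. By $(\dagger)$, the junction at $j_i$ does not depend on exponents in units that remain after that round. By Lemma 6.3, round $i$ can occur as recorded with conditional probability at most $2/(2K)$.

Thus the probability of at least $s$ rounds is at most $8^u(2m/K)^s$. Take $s=\lceil u/20\rceil$ and $K$ large. ∎

### Joining the two ends

Let $\Pi$ be the final path, which is admissible. Follow the quantity $h(w_j^{-1}\xi)$ along the word. It increases by a bounded amount at each nonseparating letter, and is unchanged at other letters outside retained units. Across a retained unit it drops by at least one, unless it is already zero.

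By (6), the number of retained units entered with a class other than $z$ is at most $h([a_0])+O(n/K)$. For large $K$ and $n$, this is less than $u/10$. So $\Pi$ follows the constant route at $z$ in at least $8u/10$ units.

Apply the same construction to $w_n^{-1}=g_n^{-1}\cdots g_1^{-1}$, starting at a meridian of $H'$, and translate the result by $w_n$. We can use the same units, because the sequence $c_i$ is palindromic. With probability tending to one, the resulting admissible path $\Pi'$ also follows the constant route at $z$ in at least $8u/10$ units.

Some unit therefore has the constant route in both paths. Let $c_i,c_{i+1}$ be its filling pair, with $c_i$ at position $j$. Both paths traverse the $w_j$-translate of the geodesic from $y(z,c_i)$ to $y(z,c_{i+1})$, in opposite directions. This geodesic has positive length.

Follow $\Pi$ through this geodesic, and then follow $\Pi'$ backwards. Every pair of consecutive steps occurs in $\Pi$ or $\Pi'$, so the resulting path is admissible. It joins meridians of the two handlebodies of $M(w_n)$. Units contain no forbidden positions, so no endpoint of an exceptional step is a meridian.

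Finally, the Hempel distance is at least three with probability tending to one, by Maher [Ma]. (His case $H=H'$ implies the general one, since any fixed mapping class is a product of boundedly many steps with positive probability.) Proposition 5.2 shows that $M(w_n)$ is Haken. ∎
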